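\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newcommand{\eps}{\varepsilon}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Exact Ramsey numbers of tight cycles and balanced tight trees in $k$-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the early 1970s, Rosta and, independently, Faudree and Schelp determined the two-colour Ramsey number of every cycle. We prove the corresponding exact result for long tight cycles in every uniformity: for $k\ge2$ and $n$ large, the Ramsey number of the $k$-uniform tight cycle on $n$ vertices is $n+n/\gcd(n,k)-1$. We also extend Burr's formula to hypertrees. A bounded-degree tight tree with vertex classes of sizes $t_1\le\dots\le t_k$ has Ramsey number $(1+o(1))\max_i(2t_i+t_{i+1}+\dots+t_k)$, and we find the exact value when the classes have nearly equal sizes. In particular, the tight path on $n$ vertices has Ramsey number $n+\lfloor n/k\rfloor-1$ for large $n$.
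\end{abstract}

\section{Introduction}

The \emph{Ramsey number} $R(G)$ of a $k$-uniform hypergraph (or \emph{$k$-graph}) $G$ is the least $N$ such that every red--blue colouring of the complete $k$-graph on $N$ vertices contains a monochromatic copy of $G$. Paths and cycles were among the first graphs whose Ramsey numbers were found exactly. Gerencs\'er and Gy\'arf\'as \cite{GG} showed in 1967 that the $n$-vertex path has Ramsey number $n+\lfloor n/2\rfloor-1$. Rosta \cite{Rosta} and Faudree and Schelp \cite{FS} showed that, for $n\ge5$, the $n$-vertex cycle has Ramsey number $3n/2-1$ if $n$ is even and $2n-1$ if $n$ is odd.

This paper concerns the same problems in hypergraphs. The \emph{tight cycle} $C_n^{(k)}$ has vertex set $\Z_n$, and its edges are the sets of $k$ consecutive vertices. The \emph{tight path} $P_n^{(k)}$ is defined in the same way on $[n]$. Haxell, \L uczak, Peng, R\"odl, Ruci\'nski and Skokan \cite{HLPRRS} determined $R(C_n^{(3)})$ asymptotically, and conjectured that $R(C_n^{(k)})=(1+1/\gcd(n,k)+o(1))n$ for all $k$. For $n$ divisible by $k$, this was proved by Lo and Pfenninger \cite{LP4} when $k=4$ and by Pfenninger \cite{Pf} in general, which also gives the asymptotics for tight paths. These results all have an error term $o(n)$. Exact values are known for $3$-uniform loose paths and cycles \cite{OS}, but we are not aware of an exact result for long tight paths or cycles in any uniformity $k\ge3$.

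We determine the exact value for all long tight cycles.

\begin{theorem}\label{thm:cycle}
For every $k\ge2$ there exists $n_0$ such that for all $n\ge n_0$,
\[R(C_n^{(k)})=n+\frac{n}{\gcd(n,k)}-1.\]
\end{theorem}

Thus the construction behind the conjecture of \cite{HLPRRS} cannot be improved by even one vertex.

Our method applies equally to trees. For a tree with bipartition classes of sizes $t_1\le t_2$, Burr \cite{Burr} conjectured that the Ramsey number is $\max\{2t_1+t_2,2t_2\}-1$. This fails for some double stars, even asymptotically \cite{NSZ}. For trees whose maximum degree is small compared with their order, it was proved asymptotically by Haxell, \L uczak and Tingley \cite{HLT} and exactly by Montgomery, Pavez-Sign\'e and Yan \cite{MPY}.

A \emph{tight tree} is a $k$-graph with edges $e_1,\dots,e_m$ in which each $e_a$ with $a\ge2$ arises from an earlier edge by replacing one vertex with a vertex outside $e_1\cup\dots\cup e_{a-1}$. Its vertex set splits uniquely into $k$ \emph{classes}, each meeting every edge once. Writing $t_1\le\dots\le t_k$ for their sizes, we set
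\[R_B(T)=\max_{i\in[k]}\,(2t_i+t_{i+1}+\dots+t_k).\]
For $k=2$ this is the maximum in Burr's formula. We write $\Delta(T)$ for the maximum number of edges at a vertex.

\begin{theorem}\label{thm:tree}
For all $k\ge2$, $\Delta\in\N$ and $\eps>0$ there exists $n_0$ such that every $k$-uniform tight tree $T$ on $n\ge n_0$ vertices with $\Delta(T)\le\Delta$ satisfies
\[R_B(T)-1\le R(T)\le R_B(T)+\eps n.\]
\end{theorem}

When the classes have similar sizes, the lower bound is the truth.

\begin{theorem}\label{thm:balanced}
For all $k\ge2$ and $\Delta\in\N$ there exist $\eta>0$ and $n_0$ such that every $k$-uniform tight tree $T$ on $n\ge n_0$ vertices with $\Delta(T)\le\Delta$ and $t_k-t_1\le\eta n$ satisfies $R(T)=n+t_1-1$. In particular, $R(P_n^{(k)})=n+\lfloor n/k\rfloor-1$ for all large $n$.
\end{theorem}

Our starting point is the way Pehova and Petrova \cite{PP} embed loose spanning trees under a degree condition. They cut the tree into pieces and assign each piece to an edge of a matching in a reduced graph. The first few levels of the piece are then spent travelling to that edge along a connected structure, in such a way that the vertex classes arrive in the desired order. Their connected structure is a tight Hamilton cycle, which a colouring need not provide, so we have to find a substitute. The proof has three steps.

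\paragraph{Step 1.} Determine which permutations of an edge can be produced by travelling in a monochromatic tight component. The components form a tree, and we show that each inner node of this tree either produces all permutations or consists of all edges with a fixed number of vertices in some set (Lemma~\ref{lem:rigid}). It follows that either one component has room to spare, or the colouring resembles an extremal one. This step, like the earlier work on tight cycles, builds on the connected matching method of \L uczak \cite{Luc}.

\paragraph{Step 2.} If there is room to spare, assign the pieces to weakly regular tuples of clusters and travel to them through a reservoir (Lemma~\ref{lem:embed}). To pass from Step~1 to the host we sample a bounded number of vertices, in the spirit of \cite{Lang,LS}. Strong hypergraph regularity is not needed.

\paragraph{Step 3.} In a nearly extremal colouring, sort the vertices into two sides according to their links. If this is possible, one side is large enough, and we finish with absorbing stars like those of \cite{BMPP,PP} (Lemma~\ref{lem:absorb}). If it is not, a single vertex suffices to close a cycle of the required length (Lemma~\ref{lem:twist}).

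\medskip
Section~\ref{sec:prelim} contains the lower bounds and our tools. The three steps occupy Sections~\ref{sec:comp}, \ref{sec:room} and~\ref{sec:extremal}. We deduce the theorems in Section~\ref{sec:proof} and list some open problems in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Throughout, $k\ge2$, and a \emph{colouring} on $V$ is a red--blue colouring of the $k$-subsets of $V$, which we also call edges. An \emph{ordered edge} is a tuple in $V^k$ with distinct entries; it has the colour of its underlying set. For a permutation $\sigma$ of $[k]$ we put $x^\sigma=(x_{\sigma(1)},\dots,x_{\sigma(k)})$. We abbreviate $(f\setminus\{u\})\cup\{z\}$ to $f-u+z$. For disjoint sets $X,Y$, the \emph{layer} $L_j=L_j(X,Y)$ consists of the sets with $j$ vertices in $X$ and $k-j$ in $Y$.

Two vertices of a $k$-graph are \emph{neighbours} if some edge contains both, and distances refer to this relation. The set of neighbours of $u$ is $N(u)$. The \emph{link} of $u$ consists of the sets $e-u$ for edges $e\ni u$. Constants in a hierarchy $\alpha\ll\beta$ are chosen from right to left, each sufficiently small in terms of those to its right. Implicit constants in $O(\cdot)$ depend only on $k$ and $\Delta$, unless stated otherwise. We omit rounding where it is immaterial.

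\subsection{The structure of tight trees}

The edge from which $e_a$ arises is its \emph{parent}. This makes the edges of a tight tree the nodes of an ordinary tree rooted at $e_1$, so we may speak of depth and descendants. Given a set of edges called \emph{seeds}, with $e_1$ among them, the \emph{piece} of a seed $e$ consists of the proper descendants $f$ of $e$ with no seed strictly between $e$ and $f$. The \emph{new vertices} of a piece are those introduced by its edges. Every vertex of an edge in the piece of $e$ is either new or lies in $e$.

\begin{lemma}\label{lem:pieces}
Let $\ell,L\in\N$ and $q=(k\Delta)^{k\ell\Delta+1}$. In a tight tree on at most $N$ vertices with maximum degree at most $\Delta$, one can choose at most $N/L+1$ seeds, all at depths divisible by $k$, so that every piece has at most $qL$ edges and every seed in the piece of $e$ is at distance more than $\ell$ from $e$.
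\end{lemma}
\begin{proof}
Let $p=k\ell\Delta$. Consider the edges $e$ of depth divisible by $p$ in order of decreasing depth. Make $e$ a seed if $e=e_1$, or if at least $L$ of its proper descendants do not yet belong to a piece. There are at most $N/L+1$ seeds. Each edge has at most $k\Delta$ children, so at most $q$ edges lie within $p$ generations below a seed $e$. Any other edge of its piece lies below a non-seed exactly $p$ generations below $e$, and each such non-seed accounts for fewer than $L$ edges. So the piece has at most $qL$ edges.

The edges containing a given vertex form a subtree of the rooted tree with at most $\Delta$ nodes. Let $v_0,\dots,v_a$ be a shortest path from $e$ to a seed $e'$ in its piece. The union of the subtrees of $v_0,\dots,v_a$ is connected and contains $e$ and $e'$, so it has more than $p$ nodes. Hence $(a+1)\Delta>p$, and $a>\ell$.
\end{proof}

\subsection{The lower bounds}

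The construction for cycles is that of \cite{HLPRRS}; see also \cite{LP4}.

\begin{proposition}\label{prop:lower}
Let $n>k$ and $d=\gcd(n,k)$. Then $R(C_n^{(k)})\ge n+n/d-1$, and $R(T)\ge R_B(T)-1$ for every tight tree $T$.
\end{proposition}
\begin{proof}
Take disjoint sets $X,Y$, and colour $e\subseteq X\cup Y$ by the parity of $|e\cap X|$. If $f$ and $f-u+z$ have the same colour, then $u$ and $z$ lie on the same side.

For the cycle let $|X|=n/d-1$ and $|Y|=n-1$. Along a monochromatic $C_n^{(k)}$, membership of $X$ has periods $k$ and $n$, and hence period $d$. So the number of its vertices in $X$ is a multiple of $n/d$ and must be zero. But $Y$ is too small to contain the cycle.

For the tree fix $i$, and let $|X|=t_i-1$ and $|Y|=t_i+\dots+t_k-1$. Each class of a monochromatic copy of $T$ lies on one side. None of the classes $i,\dots,k$ fits into $X$, and together they do not fit into $Y$.
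\end{proof}

\subsection{Fractional packings}

A \emph{weight vector} is a vector $\tau=(\tau_1,\dots,\tau_k)$ of positive reals with sum $1$. We write $\tau(I)=\sum_{i\in I}\tau_i$ and $\tau_{\min}=\min_i\tau_i$. The \emph{gap} of $\tau$ is the largest difference between consecutive elements of $\{\tau(I):I\subseteq[k]\}$. It lies between $\tau_{\min}$ and $1$.

A \emph{$\tau$-packing} in a set $D$ of ordered edges is a function $\omega:D\to[0,\infty)$ under which every vertex $v$ has \emph{load} $\sum_{i}\sum_{x:\,x_i=v}\tau_i\omega(x)$ at most $1$. Its \emph{size} is $\sum_x\omega(x)$, which is also the total load. Let $\nu(D)$ be the maximum size; $\tau$ will be clear from the context. For a family of $k$-sets, $\nu$ refers to all their orderings. By linear programming duality, $\nu(D)$ is the least total weight of a \emph{cover}, that is, of a function $w:V\to[0,\infty)$ with $\sum_i\tau_iw(x_i)\ge1$ for all $x\in D$. For \emph{uniform} $\tau=(1/k,\dots,1/k)$, the value of $\nu$ on a family of $k$-sets is $k$ times its fractional matching number.

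\subsection{Counting, concentration and regularity}

We use McDiarmid's inequality \cite{McD}: if $F$ is a function of $m$ independent random variables, and changing one of them changes $F$ by at most $C$, then each of $F\ge\E F+t$ and $F\le\E F-t$ has probability at most $\exp(-2t^2/(mC^2))$. The next lemma goes back to Erd\H{o}s \cite{Erd}.

\begin{lemma}\label{lem:box}
Let $B\subseteq U_1\times\dots\times U_h$ have density at least $\rho$, and choose $b$ elements of each $U_i$ independently and uniformly. With probability at least $\rho^{b^h}$, all $b^h$ transversals lie in $B$. Consequently, if $1/|V|\ll\rho,1/b,1/h$, then every subset of $V^h$ of density at least $\rho$ contains a product of $h$ disjoint sets of size $b$.
\end{lemma}
\begin{proof}
We use induction on $h$. Let $p$ be the proportion of $u\in U_1$ that extend every transversal of the elements chosen in $U_2,\dots,U_h$ to a member of $B$. The probability in question is $\E p^b\ge(\E p)^b$, and $\E p\ge\rho^{b^{h-1}}$ by induction and convexity. For the consequence, note that two of the chosen elements coincide with probability at most $(bh)^2/|V|$.
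\end{proof}

Given $D\subseteq V^k$ and a partition of $V$ into \emph{clusters}, a \emph{box} is a product $B=U_1\times\dots\times U_k$ of clusters, not necessarily distinct. It is \emph{$\delta$-regular} if the density of $D$ in $U_1'\times\dots\times U_k'$ is within $\delta$ of its density $d(B)$ in $B$ whenever $U_i'\subseteq U_i$ and $|U_i'|\ge\delta|U_i|$ for all $i$. We need the weak regularity lemma \cite{Chung,FR} in the following ordered form.

\begin{lemma}\label{lem:reg}
For all $\delta>0$ and $k$ there is $t_0$ such that every $D\subseteq V^k$ admits a partition of $V$ into at most $t_0$ clusters whose irregular boxes contain at most $\delta|V|^k$ tuples in total.
\end{lemma}
\begin{proof}
The quantity $\sum_B|B|d(B)^2/|V|^k$ lies in $[0,1]$, and no term decreases under refinement. If a partition fails, refine it by all the sets $U_i'$ in one witness for each irregular box. The contribution of an irregular box $B$ then grows by at least $\delta^{k+2}|B|/|V|^k$. So, starting from the trivial partition, we stop within $\delta^{-k-3}$ rounds.
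\end{proof}

\section{Finding a large component}\label{sec:comp}

In this section we fix a colouring on a set $V$ of $s>k$ vertices. Two $k$-sets are \emph{adjacent} if they share $k-1$ vertices. This defines a connected graph $J$, and a \emph{component} is a maximal monochromatic set of edges that is connected in $J$. Let $\cT$ be the graph on the components in which two are joined if they contain adjacent edges. Our first lemma is a version of a lemma of Lo and Pfenninger \cite{LPk}, which is also central in \cite{Pf}.

\begin{lemma}\label{lem:tree}
The graph $\cT$ is a tree.
\end{lemma}
\begin{proof}
We first show that every cycle of $J$ is a sum of triangles modulo $2$. Take $V=[s]$ and rank the $k$-sets by $\sum_{v\in e}2^v$. The lower neighbours of $e$ are the sets $e-u+z$ with $z<u$. They form a connected subgraph: each is equal or adjacent to $e-u+z_0$, where $z_0=\min(V\setminus e)$, and the latter sets are pairwise adjacent. Given a subgraph of $J$ with even degrees, let $e$ be its highest non-isolated node. Pair up its neighbours, join each pair by a path through lower neighbours of $e$, and add the triangles that these paths form with $e$. This isolates $e$, and the claim follows by induction.

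If $CC'$ lay on a cycle of $\cT$, some cycle of $J$ would step between $C$ and $C'$ exactly once. But a triangle of $J$ meets at most two components, so it steps between $C$ and $C'$ an even number of times. Hence $\cT$ is acyclic, and it is clearly connected.
\end{proof}

A \emph{move} is a pair of ordered edges of the same colour that differ in exactly one coordinate. An \emph{ordered component} is a maximal set of ordered edges connected by moves. For an edge $f$, let $\Gamma_f$ be the group of permutations $\pi$ of $f$ such that a sequence of moves leads from an ordering $(x_1,\dots,x_k)$ of $f$ to $(\pi(x_1),\dots,\pi(x_k))$. It does not depend on the ordering. Such groups appear in work of Sankar \cite{San}, and a related notion of rotation in \cite{CL}. A component is \emph{full} if $\Gamma_f=\Sym(f)$ for one of its edges $f$. In that case all orderings of its edges form a single ordered component.

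Moving along $f,\ f-u+z,\ f-u'+z,\ f$ shows that
\begin{equation}\label{eq:swap}
\text{if $f$, $f-u+z$ and $f-u'+z$ have the same colour, then }(u\ u')\in\Gamma_f.
\end{equation}
In particular, a component containing all $k$-subsets of a $(k+1)$-set is full.

\begin{lemma}\label{lem:rigid}
A component with at least two neighbours in $\cT$ is full, or equals $L_h(X,Y)$ for some partition $V=X\cup Y$ and some $0<h<k$.
\end{lemma}
\begin{proof}
Let $C$ be such a component, say red, and suppose it is not full. For $f\in C$ and $z\notin f$, the set $f+z$ contains a blue edge. Its blue edges are pairwise adjacent, so they lie in one component $\beta_f(z)$. Call $f$ \emph{split} if $\beta_f$ is not constant. If no edge were split, then adjacent $f,f'\in C$ would have the same constant value, determined by $f\cup f'$, and $C$ would have only one neighbour. So a split edge exists.

Let $f$ be split, and put $R_z=\{u\in f: f-u+z\text{ is red}\}\neq f$. By \eqref{eq:swap}, $\Sym(R_z)\subseteq\Gamma_f$. Suppose $\beta_f(z)\ne\beta_f(z')$. Since $f-u+z$ and $f-u+z'$ are adjacent, they are not both blue, so $R_z\cup R_{z'}=f$. Also $R_z\cap R_{z'}=\emptyset$, as otherwise $\Sym(R_z)$ and $\Sym(R_{z'})$ would generate $\Sym(f)$. Thus $R_{z'}=f\setminus R_z$. It follows that $\beta_f$ takes exactly two values and that $R_z$ depends only on $\beta_f(z)$. Hence there is a partition $V=X\cup Y$, with both parts meeting both $f$ and $V\setminus f$, such that
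\begin{equation}\label{eq:split}
f-u+z\text{ is red if and only if $u$ and $z$ lie in the same part.}
\end{equation}
The two values of $\beta_f$ are taken on $X\setminus f$ and on $Y\setminus f$.

Let $f'=f-u+z$ be red, say with $u,z\in X$. Pick $v\in f\cap Y$ and $y\in Y\setminus f$. Then $f'$ is adjacent to the blue edges $f-v+z$ and $f-u+y$, which lie in different components. So $f'$ is split, with a partition $X'\cup Y'$ that we name so that $z\in X'$. For $z'\notin f'$, the edge $f'-z+z'=f-u+z'$ is red exactly when $z'\in X$. By \eqref{eq:split} for $f'$ we get $X'\setminus f'=X\setminus f'$, and in particular $u\in X'$. For $v'\in f'-z$, the edge $f'-v'+u=f-v'+z$ is red exactly when $v'\in X$, so $X'\cap f'=X\cap f'$. Thus $X'=X$.

As $C$ is connected, all its edges satisfy \eqref{eq:split} with the same partition. Layers are connected in $J$, so $C=L_h$ with $h=|f\cap X|$.
\end{proof}

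We now combine these two lemmas with duality.

\begin{lemma}\label{lem:pointer}
Let $1/s\ll1/k$, let $\tau$ be a weight vector and let $0<M\le s-k$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item Some full component $C$ has $\nu(C)\ge M$.
\item Some component $L_h(X,Y)$, with $V=X\cup Y$ and $0<h<k$, has $\nu(L_h)\ge M$.
\item The $k$-sets can be partitioned into $A$ and $B$ with $\nu(A),\nu(B)<M$, so that whenever $e\in A$ and $e'\in B$ are adjacent, $e$ is red and $e'$ is blue.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be a component with $\nu(C)<M$, and let $w$ be an optimal cover of $C$. Call a $k$-set \emph{light} if some ordering $x$ of it has $\sum_i\tau_iw(x_i)<1$. More than $k$ vertices have $w<1$, so some $(k+1)$-set has only light $k$-subsets. Replacing a vertex by one of no larger weight preserves lightness. Hence every light set is joined through light sets to a fixed set of $k$ vertices of least weight. No edge of $C$ is light, so all light sets lie in a single branch of $\cT-C$. The edges outside this branch are covered by $w$, so they have $\nu<M$. We let $C$ \emph{point} to its neighbour in this branch.

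If two components point to each other, the two sides of the edge of $\cT$ between them satisfy (c). Otherwise, start at a full component, which exists by Ramsey's theorem, and follow the pointers. We never backtrack, so we stop at some $C$ with $\nu(C)\ge M$. If $C$ is the starting component, it is full. If it is any other leaf, it is the entire branch that was pointed to, so it contains all $k$-subsets of a $(k+1)$-set and is again full. In the remaining case Lemma~\ref{lem:rigid} applies.
\end{proof}

The next lemma handles case (b). For $I\subseteq[k]$, let $D_I$ be the set of ordered edges $x$ with $\{i:x_i\in X\}=I$.

\begin{lemma}\label{lem:layers}
Suppose that $\tau_{\min}M>k$, and that in Lemma~\ref{lem:pointer} (b) holds and (a) fails. Let $W=[1-|Y|/M,\ |X|/M]$. Call $j$ \emph{feasible} if some convex combination of the numbers $\tau(I)$ with $|I|=j$ lies in $W$. Then
\begin{enumerate}[label=(\roman*)]
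\item $h$ is feasible, and $L_j$ is a component for every feasible $j$ with $0<j<k$;
\item if $\tau(I)\in W$, then $\nu(D_I)\ge M$ and $D_I$ lies in one ordered component.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a packing of size $M$ in $L_j$. Its total load on $X$ is $M$ times a convex combination of the numbers $\tau(I)$ with $|I|=j$, and the remaining load is on $Y$. So $j$ is feasible. In particular $h$ is feasible, whence $|X|,|Y|\ge\tau_{\min}M>k$. Conversely, by spreading weight evenly over each $D_I$, we see that $\nu(L_j)\ge M$ for feasible $j$, and that $\nu(D_I)\ge M$ if $\tau(I)\in W$. The smallest and the largest value of $\tau(I)$ with $|I|=j$ both increase with $j$, so the feasible $j$ form an interval.

If $L_j$ is monochromatic and $f\in L_j$, then \eqref{eq:swap} gives $\Gamma_f\supseteq\Sym(f\cap X)\times\Sym(f\cap Y)$. As $L_j$ is connected, each $D_I$ with $|I|=j$ then lies in one ordered component. It therefore suffices to show that, if $L_j$ is a component and $j+1$ is feasible, then $L_{j+1}$ is monochromatic, and is a component unless $j+1=k$. The argument for $j-1$ is symmetric.

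Every edge of $L_{j+1}$ is adjacent to an edge of $L_j$, so it has the opposite colour. Suppose $j+1<k$ and the component $C$ containing $L_{j+1}$ is larger than $L_{j+1}$. Then $C$ contains an edge $f-y+z$ with $f\in L_{j+1}$, $y\in Y$ and $z\in X$. By \eqref{eq:swap}, $\Gamma_f$ contains $(u\ y)$ for $u\in f\cap X$. So $C$ is full and $\nu(C)\ge M$, a contradiction.
\end{proof}

Case (c) is a fractional version of the Ramsey problem for matchings. The next proof adapts the classical arguments for that problem \cite{AFL,BES}.

\begin{lemma}\label{lem:bowtie}
If $A$ and $B$ partition the $k$-sets, then $\max\{\nu(A),\nu(B)\}\ge(s-k)/(1+\tau_{\min})$.
\end{lemma}
\begin{proof}
Say $\tau_1=\tau_{\min}$. Consider pairs $(x,y)$ of orderings of an edge of $A$ and an edge of $B$ that differ only in the first coordinate. Let unit weight on such a pair put load $\tau_1$ on each of $x_1$ and $y_1$, and load $\tau_i$ on $x_i$ for $i\ge2$. Choose weights on the pairs, with all loads at most $1$, of maximum total $p$. Then $\nu(A),\nu(B)\ge p$.

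By maximality, the $k$-subsets of the set of vertices of load less than $1$ all lie in the same family, say $A$. We can pack these $k$-sets into the remaining capacity until fewer than $k$ vertices have capacity left. So $\nu(A)\ge p+s-(1+\tau_1)p-k=s-k-\tau_1p$. Together with $\nu(A)\ge p$, this proves the lemma.
\end{proof}

For the exact results we need to know when this bound is nearly attained.

\begin{lemma}\label{lem:bowtiestab}
Let $1/s\ll\eps\ll\gamma,1/k$ and let $\tau$ be uniform. Suppose $A$ and $B$ partition the $k$-sets and $\nu(A),\nu(B)\le(\frac{k}{k+1}+\eps)s$. Then there are $j\in[k]$ and disjoint sets $X,Y$ with $|X|\ge(\frac j{k+1}-\gamma)s$ and $|Y|\ge(\frac{k+1-j}{k+1}-\gamma)s$ such that $L_j\subseteq A$ and $L_{j-1}\subseteq B$.
\end{lemma}
\begin{proof}
Take a maximal family $\mathcal S$ of disjoint $(k+1)$-sets, each containing an edge of $A$ and an edge of $B$. The $k$-sets on the uncovered vertices all lie in one of $A$ and $B$, which therefore has a matching of size at least $(s-|\mathcal S|)/k-1$. Hence $|\mathcal S|\ge(\frac1{k+1}-2\eps)s$.

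By duality there are $w,w':V\to[0,\infty)$, each of total weight at most $(\frac1{k+1}+\eps)s$, with $w(e)\ge1$ on $A$ and $w'(e)\ge1$ on $B$. Here $w(e)=\sum_{v\in e}w(v)$. Every $S\in\mathcal S$ has $w(S),w'(S)\ge1$. So, with $\zeta=\sqrt\eps$, after discarding at most $6\zeta s$ sets we may assume $w(S),w'(S)\le1+\zeta$. Partition each $S$ into the non-empty sets $X_S=\{u:S-u\in B\}$ and $Y_S=\{u:S-u\in A\}$. Then $w'\le\zeta$ on $X_S$ and $w\le\zeta$ on $Y_S$.

Let $X_0$ consist of $k$ vertices of $\bigcup X_S$ with least $w$, and let $\alpha$ be the maximum of $w$ on $X_0$. Define $Y_0$ and $\alpha'$ likewise from $\bigcup Y_S$ and $w'$. Discard the sets meeting $X_0\cup Y_0$. Let $S$ be a remaining set and $j=|X_S|$. Then $j\alpha\le1+\zeta$ and $(k+1-j)\alpha'\le1+\zeta$. An edge $e\in L_j(X_0,Y_0)$ has $w'(e)\le k\zeta+(k-j)\alpha'<1$. So $e\in A$, and hence $j\alpha+k\zeta\ge1$. Thus $|j\alpha-1|\le k\zeta$, which forces $j$ to be the same for all remaining $S$. Moreover, each $u\in X_S$ satisfies
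\[w(u)\le1+\zeta-(j-1)\alpha\le1/j+(k+1)\zeta.\]
Symmetrically, $w'\le1/(k+1-j)+(k+1)\zeta$ on $Y_S$.

Let $X$ and $Y$ be the unions of the remaining sets $X_S$ and $Y_S$. They have the required sizes. Edges of $L_{j-1}$ have $w(e)<1$ and edges of $L_j$ have $w'(e)<1$, as needed.
\end{proof}

We end the section with the two statements used later.

\begin{proposition}\label{prop:treecomp}
Let $1/s\ll\lambda,1/k$, and let $\tau$ have gap at most $g\le1$ and $\tau_{\min}\ge\lambda$. Then some ordered component $D$ has $\nu(D)\ge(s-k)/(1+g)$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:pointer} with $M=(s-k)/(1+g)$. Lemma~\ref{lem:bowtie} rules out (c), and under (a) we are done. Otherwise, the closed interval $W$ of Lemma~\ref{lem:layers} has length $s/M-1\ge g$ and contains $|X|/s\in[0,1]$. So it contains some $\tau(I)$, and Lemma~\ref{lem:layers}(ii) applies.
\end{proof}

When a divisor $d$ of $k$ and an integer $0\le a<d$ are given, we write $j_1=ak/d$ and $j_2=(a+1)k/d$.

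\begin{proposition}\label{prop:cyclecomp}
Let $1/s\ll\eps\ll\gamma,1/k$, let $\tau$ be uniform, and let $\sigma$ have $d$ cycles of length $k/d$. Then one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item Some ordered component $D$ satisfies $D^\sigma=D$ and $\nu(D)\ge(\frac d{d+1}+\eps)s$.
\item There are $0\le a<d$ and disjoint sets $X,Y$ with $|X|\ge(\frac{a+1}{d+1}-\gamma)s$ and $|Y|\ge(\frac{d-a}{d+1}-\gamma)s$ such that $L_{j_1},\dots,L_{j_2}$ are monochromatic, in alternating colours.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:pointer} with $M=(\frac d{d+1}+\eps)s$. Case (a) gives (I). In case (c), Lemma~\ref{lem:bowtie} forces $d=k$, and Lemma~\ref{lem:bowtiestab} gives (II) with $a=j-1$. Indeed, every edge of either of the two layers is adjacent to an edge of the other.

Otherwise Lemma~\ref{lem:layers} applies, and $j$ is feasible exactly when $j/k\in W$. If a multiple $j$ of $k/d$ is feasible, let $I$ be a union of cycles of $\sigma$ with $|I|=j$. The map $x\mapsto x^\sigma$ permutes the ordered components and fixes $D_I$, so (I) holds. If not, then $j_1<h<j_2$ for some $a$, with $j_1$ and $j_2$ infeasible. This means that $|X|<(a+1)M/d$ and $|Y|<(d-a)M/d$. As $|X|+|Y|=s$, the bounds in (II) hold even with $\eps$ in place of $\gamma$. These bounds make every $j$ with $j_1<j<j_2$ feasible. So all these layers are components, and (II) follows.
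\end{proof}

\section{Embedding with room to spare}\label{sec:room}

From now on we work with a colouring on a set $V$ of $N$ vertices, where $N$ is large. We first transfer the results of Section~\ref{sec:comp} to a form in which there are many ways to travel, and then carry out the embedding.

For $x,y\in V^k$, a \emph{mix} of $x$ and $y$ is a tuple $z$ with $z_i\in\{x_i,y_i\}$ for all $i$. Write $x\sim y$ if all their mixes are ordered edges of one colour. If $x\sim y$ and the two tuples are disjoint, then their concatenation is a monochromatic tight path. An \emph{$h$-route} from $x$ to $y$ is a sequence $z^1,\dots,z^h$ with $x\sim z^1\sim\dots\sim z^h\sim y$.

\begin{definition}
A set $D$ of ordered edges is \emph{$r$-linked} if for all $x,y\in D$, possibly equal, there is $h\in[r]$ such that at least $N^{kh}/r$ $h$-routes lead from $x$ to $y$. A $\tau$-packing $\omega$ is \emph{$(r,\sigma)$-robust} if all its values are at most $r/N^{k-1}$, and there is an $r$-linked set $D$ with $x,x^\sigma\in D$ whenever $\omega(x)>0$.
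\end{definition}

Note that a linked set is monochromatic. The middle part of the next proof is the connecting argument for inseparable graphs from \cite{EMRSS}.

\begin{lemma}\label{lem:linked}
Let $1/N\ll1/r\ll\eta,1/k$. There is a family $\mathcal D$ of disjoint $r$-linked sets such that all but at most $\eta N^{k+1}$ moves $(x,y)$ have $x$ and $y$ in the same member of $\mathcal D$.
\end{lemma}
\begin{proof}
Choose $1/r\ll1/m\ll\xi\ll\eta,1/k$, and regard $\sim$ as a graph on $V^k$, ignoring loops. Start with one part $V^k$. As long as some part can be split into $U,U'$ with fewer than $\xi|U||U'|$ edges between them, split it. Let $\mathcal D$ consist of the final parts of size at least $\xi N^k$. At most $\xi N^{2k}$ edges of the graph do not lie inside a member of $\mathcal D$; call them \emph{lost}.

Let $x\in D\in\mathcal D$ and $u=|D|$. The graph induced on $D$ has minimum degree at least $\xi u/2$. Let $A_0$ be the neighbourhood of $x$ in $D$. Obtain $A_{i+1}$ from $A_i$ by adding all members of $D$ with at least $\xi^2u/4$ neighbours in $A_i$. There are at least $\xi|A_i||D\setminus A_i|$ edges between $A_i$ and $D\setminus A_i$, so at least a $\xi/2$ proportion of $D\setminus A_i$ is added. Hence $|D\setminus A_{m-1}|\le\xi u/4$, and every $y\in D$ has at least $\xi u/4$ neighbours in $A_{m-1}$. By induction on $i<m$ and the pigeonhole principle, if $y$ has at least $\xi^2u/4$ neighbours in $A_i$, then for some $h\in[i+1]$ at least $(\xi^2u/(4m))^h$ $h$-routes lead from $x$ to $y$. So $D$ is $r$-linked.

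Suppose that more than $\eta N^{k+1}$ moves are \emph{bad}, that is, not inside a member of $\mathcal D$. At least $\frac\eta{2k}N^{k+1}$ of them have the same colour and change the same coordinate $i$. Encode these as points $(x,y_i)$ of a set $B\subseteq V^{k+1}$. Choose $(x,y_i)$ and $(z,z')$ in $V^{k+1}$ independently and uniformly, and let $y$ be $x$ with its $i$th entry replaced by $y_i$. By Lemma~\ref{lem:box}, with probability at least $(\eta/2k)^{2^{k+1}}$ all mixes of the two points lie in $B$. In that event $x\sim z\sim y$ and $(x,y)$ is bad, so one of $(x,z)$ and $(y,z)$ is a lost edge or a loop. Each of these pairs is uniform in $V^k\times V^k$, so the event has probability at most $2(2\xi+N^{-k})$. This is a contradiction.
\end{proof}

A \emph{sample} is a sequence $v_1,\dots,v_s$ of independent uniform vertices of $V$. When we say that a sample has a property of colourings, we mean that its vertices are distinct and that the colouring induced on them has the property.

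\begin{lemma}\label{lem:sample}
Let $1/N\ll1/r\ll1/s\ll\eps,\lambda,1/k$, and let $\tau_{\min}\ge\lambda$ and $\mu\ge1/3$. Suppose that with probability at least $1/2$ a sample has an ordered component $D_0$ with $D_0^\sigma=D_0$ and $\nu(D_0)\ge\mu s$. Then there is an $(r,\sigma)$-robust $\tau$-packing of size at least $(\mu-\eps)N$.
\end{lemma}
\begin{proof}
Take $\mathcal D$ from Lemma~\ref{lem:linked} with $\eta=1/(10ks^{k+1})$, and write $D^*=\{x\in D:x^\sigma\in D\}$. For a tuple $a\in[s]^k$ with distinct entries, put $v_a=(v_{a_1},\dots,v_{a_k})$. For $D\in\mathcal D$ define the random variable $F_D=\nu(\{a:v_a\in D^*\})$, where the packing is on the ground set $[s]$. Changing one vertex of the sample changes $F_D$ by at most $1/\lambda$.

The sample contains a bad move with probability at most $1/10$. If it contains none, then $D_0$, which has more than one element, lies in some $D\in\mathcal D$ and hence in $D^*$. So with probability at least $2/5$ there are $a$ and $D$ with $v_a\in D$ and $F_D\ge\mu s$.

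Let $\Theta=\max_D\E F_D$. Fix $a$ and condition on $v_a$. This determines the member $D$ containing $v_a$, if there is one, and the conditional mean of $F_D$ is at most $\Theta+k/\lambda$. By McDiarmid's inequality, $F_D$ exceeds $\Theta+k/\lambda+\eps s/2$ with probability at most $\exp(-\eps^2\lambda^2s/2)$. A union bound over the at most $s^k$ choices of $a$ gives $\Theta\ge(\mu-\eps)s$.

Fix $D$ attaining $\Theta$. For each outcome of the sample choose a packing $\omega'$ of size $F_D$ in $\{a:v_a\in D^*\}$, and define
\[\omega(x)=\frac Ns\,\E\sum_{a:\,v_a=x}\omega'(a).\]
Then $\omega$ is supported on $D^*$ and has size $N\Theta/s$. The load at a vertex $v$ is at most $\frac Ns\E|\{i:v_i=v\}|=1$. Finally, $\omega'(a)\le k$, so $\omega(x)\le ks^{k-1}/N^{k-1}$.
\end{proof}

\begin{definition}\label{def:extremal}
Let $d$ divide $k$. The colouring is \emph{$(d,\delta)$-extremal} if there are $0\le a<d$, a partition $V=X\cup Y$ with $|X|\ge(\frac{a+1}{d+1}-\delta)N$ and $|Y|\ge(\frac{d-a}{d+1}-\delta)N$, and alternating colours $c_{j_1},\dots,c_{j_2}$, such that at most $\delta N^k$ edges are \emph{wrong}. Here an edge is wrong if it lies in some $L_j$ with $j_1\le j\le j_2$ and does not have colour $c_j$.
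\end{definition}

To find such a partition we let a few sampled vertices determine it, as in property testing \cite{GGR}.

\begin{lemma}\label{lem:dichotomy}
Let $1/N\ll1/r\ll\eps\ll\delta,1/k$, let $\tau$ be uniform, and let $\sigma$ have $d$ cycles of length $k/d$. If the colouring is not $(d,\delta)$-extremal, then there is an $(r,\sigma)$-robust $\tau$-packing of size at least $(\frac d{d+1}+\eps)N$.
\end{lemma}
\begin{proof}
Choose $1/r\ll1/s\ll\eps\ll\gamma\ll\delta,1/k$, and apply Proposition~\ref{prop:cyclecomp} to a sample, with $2\eps$ in place of $\eps$. By Lemma~\ref{lem:sample}, it suffices to show that (II) has probability less than $1/3$.

A \emph{guess} consists of $a$, alternating colours $c_{j_1},\dots,c_{j_2}$, and $k-1$ indices in $[s]$. If the vertices with these indices form a $(k-1)$-set $f$, put $X=\{v\notin f:f+v\text{ has colour }c_{j_1+1}\}$ and $Y=V\setminus X$. Suppose the sample satisfies (II) with sets $X_0,Y_0$. Take the guess with the same $a$ and colours in which $f$ has $j_1$ vertices in $X_0$ and $k-1-j_1$ in $Y_0$. Then $X_0\setminus f\subseteq X$ and $Y_0\setminus f\subseteq Y$. So, of the other vertices of the sample,
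\begin{itemize}
\item at least $(\frac{a+1}{d+1}-\gamma)s-k$ lie in $X$, and at least $(\frac{d-a}{d+1}-\gamma)s-k$ lie in $Y$;
\item at most $2\gamma s$ disjoint $k$-sets are wrong with respect to $X,Y$, since each contains a vertex outside $X_0\cup Y_0$.
\end{itemize}

Now fix a guess and condition on $f$. The partition $X\cup Y$ fails Definition~\ref{def:extremal}. If $X$ or $Y$ is too small, the first property has probability at most $e^{-\gamma^2s}$. If more than $\delta N^k$ edges are wrong, split the other indices into groups of $k$. Each group independently gives a wrong edge with probability at least $\delta$, so the second property has probability at most $e^{-\gamma^2s}$. There are at most $2ks^{k-1}$ guesses, and a union bound finishes the proof.
\end{proof}

We come to the main lemma of this section, which follows the assignment-and-travel scheme of \cite{PP}. Let $\sigma_n$ be the permutation $i\mapsto i+n$ of $[k]$, taken modulo $k$. It has $d=\gcd(n,k)$ cycles of length $k/d$.

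\begin{lemma}[Embedding Lemma]\label{lem:embed}
Let $1/N\ll\eps,1/r,1/\Delta,1/k$ and $n\in\N$. Suppose there is an $(r,\sigma)$-robust $\tau$-packing of size at least $n+\eps N$.
\begin{enumerate}[label=(\roman*)]
\item There is a monochromatic copy of every tight tree $T$ with $\Delta(T)\le\Delta$ whose $i$th class has at most $\tau_in$ vertices for each $i$.
\item If $\tau$ is uniform, $\sigma=\sigma_n$ and $n\ge N/2$, then there is a monochromatic $C_n^{(k)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\omega$ be the packing and $D$ its linked set. We may assume $\Delta\ge k$. Note that $n\le N$ and $\eps\le1$. We view the edges of $T$ as tuples ordered by class. For (i) we prove slightly more: the edge $e_1$ can be mapped to any prescribed $x\in D$, and any $k$ further vertices can be avoided.

\emph{The reservoir.} Let $\gamma=\eps/(8kr)$ and $\ell=\lceil2r\gamma^{-kr}\rceil$. Put each vertex into a set $R$ independently with probability $\gamma$. A vertex lies in at most $khN^{kh-1}$ $h$-routes from $x$ to $y$. So by McDiarmid's inequality and a union bound, we can fix $R$ with $|R|\le2\gamma N$ such that for all $x,y\in D$ there is $h\in[\ell]$ with at least $N^{kh}/\ell$ $h$-routes from $x$ to $y$ inside $R$. Consequently,
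\begin{equation}\label{eq:res}
\begin{gathered}
\text{while at most $N/(2k\ell^2)$ vertices of $R$ are used,}\\
\text{at least $N^{kh}/(2\ell)$ of these routes avoid all used vertices.}
\end{gathered}
\end{equation}
Let $q$ be as in Lemma~\ref{lem:pieces}, and choose seeds by that lemma with $L=4k\ell^2q$. Put $b=qL+\ell$.

\emph{The assignment.} Let $\delta=\eps/(4(k+3)r)$, and apply Lemma~\ref{lem:reg} to $D\cap(V\setminus R)^k$. Call a box \emph{useful} if it is $\delta$-regular, has density at least $2\delta$, and all its sides have size at least $\delta N/t_0$. At most $(2k\gamma+(k+3)\delta)N^k$ members of $D$ lie in no useful box, and they carry weight at most $\eps N/2$. So the useful boxes have total weight $\Omega\ge n+\eps N/2$.

Assign each piece independently to a useful box, choosing $B$ with probability $\omega(B)/\Omega$. The new vertices of the piece in class $i$ are assigned to the $i$th side of $B$. The expected number of vertices assigned to a cluster $U$ is at most
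\[\frac n\Omega\sum_B\ \sum_{i:\,U\text{ is side $i$ of }B}\tau_i\,\omega(B)\le\frac n\Omega|U|\le(1-\eps/4)|U|,\]
because all loads are at most $1$. The variance is at most $qLN$. By Chebyshev's inequality, we can fix an assignment in which every cluster $U$ receives at most $(1-\eps/8)|U|$ vertices.

\emph{Travelling.} Map $e_1$ to $x$, and count the vertices to be avoided as used. We embed the pieces in order of the depth of their seeds, maintaining that every embedded seed is mapped into $D$. At most $q$ new vertices of each piece will go into $R$, and the others into their assigned clusters. So at most $(N/L+1)q+2k\le N/(2k\ell^2)$ vertices of $R$ are ever used, and each side $U$ of a useful box always has at least $\eps|U|/8-2k\ge\delta|U|$ unused vertices.

Consider a seed $e$ with image $x'\in D$, whose piece is assigned to $B$. By regularity, at least $\delta(\delta^2N/t_0)^k$ tuples $y\in D\cap B$ consist of unused vertices. Apply \eqref{eq:res} to $x'$ and each such $y$, and keep the most popular value of $h$. The resulting sequences $(z^1,\dots,z^h,y)$ form a subset of $V^{k(h+1)}$ whose density is bounded below independently of $N$. By Lemma~\ref{lem:box} there are disjoint sets $W_i^a$ of $b$ unused vertices, for $a\in[h+1]$ and $i\in[k]$, whose products $W^a=W^a_1\times\dots\times W^a_k$ satisfy
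\begin{itemize}
\item $W^1,\dots,W^h\subseteq R^k$ and $W^{h+1}\subseteq D\cap B$;
\item $x'\sim z^1\sim\dots\sim z^{h+1}$ whenever $z^a\in W^a$ for all $a$.
\end{itemize}

Map the new vertices of the piece injectively, sending a vertex of class $i$ at distance $a$ from $e$ into $W_i^{\min\{a,h+1\}}$. The distances from $e$ of the vertices of an edge differ by at most one. So each edge of the piece is mapped to a mix of two consecutive terms of a sequence $x',z^1,\dots,z^{h+1}$ as above, and therefore has the colour of $D$. At most $k(k\Delta)^\ell\le q$ vertices are sent into $R$. Every seed in the piece is at distance more than $\ell\ge h$ from $e$, so it is mapped into $W^{h+1}\subseteq D$. This proves (i).

\emph{Closing the cycle.} Write $n=kn'+i$ with $0\le i<k$. The support of $\omega$ has at least $\eps N^k/r$ elements, so it contains a product of disjoint pairs $\{u_1,u_1'\},\dots,\{u_k,u_k'\}$. The sequence $u_1\dots u_ku_1'\dots u_i'$ is a tight path in the colour of $D$. It starts with $y=(u_1,\dots,u_k)\in D$ and ends with $x=(u_1',\dots,u_i',u_{i+1},\dots,u_k)^{\sigma_n}\in D$. It remains to join $x$ to $y$ through $n'-1$ further blocks of $k$ vertices.

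Run the procedure above on the tight path with $k(n'-\ell)$ vertices, starting at $x$ and avoiding $u_1,\dots,u_i$. Cut this path off after its last seed. That seed has depth divisible by $k$, so it is one of the consecutive blocks of the path, and its image $x'$ lies in $D$. The number $m$ of blocks still needed satisfies $\ell\le m\le b$. By \eqref{eq:res} and Lemma~\ref{lem:box}, for some $h\le\ell$ there are products $W^1,\dots,W^h$ of disjoint unused $b$-sets such that every choice of $z^a\in W^a$ is a route from $x'$ to $y$. Any two members of $W^1$ are related by $\sim$. Append $m-h+1$ disjoint members of $W^1$, and then one member of each of $W^2,\dots,W^h$. This closes a tight cycle on exactly $n$ vertices.
\end{proof}

\section{Embedding in extremal colourings}\label{sec:extremal}

Throughout this section $1/N\ll\theta\ll1/\Delta,1/k$ with $\Delta\ge k$, and $V=X\cup Y$ is a partition with $|X|,|Y|\ge N/(2k+2)$. For a vertex $v$, a colour $c$ and $0\le t<k$, let $p_t(v,c)$ be the probability that $v$, together with $t$ independent uniform vertices of $X$ and $k-1-t$ of $Y$, forms a $k$-set of colour $c$.

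We begin with a greedy procedure. Suppose all but at most $\theta^{k+1}N^k$ edges of a layer $L_j$ have colour $c$, and call the exceptions \emph{missing}. A set $Z$ of at most $k$ vertices is \emph{good} if it lies in at most $\theta^{k+1-|Z|}N^{k-|Z|}$ missing edges. Thus $\emptyset$ is good, and a good edge of $L_j$ has colour $c$. By double counting,
\begin{equation}\label{eq:good}
\text{if $Z$ is good and $|Z|<k$, then $Z+v$ is good for all but at most $k\theta N$ vertices $v\notin Z$.}
\end{equation}
Hence at most $k$ independent vertices, each uniform in $X$ or in $Y$, are distinct and form a good set with probability $1-O(\theta)$.

Let $G$ be a $k$-graph with $\Delta(G)\le\Delta$, with a partition $V(G)=P\cup Q$ such that every edge has exactly $j$ vertices in $P$. A \emph{good map} is an injection from a subset of $V(G)$ to $V$ that sends vertices of $P$ into $X$ and vertices of $Q$ into $Y$, and under which the mapped part of every edge has a good image. By \eqref{eq:good}, when a good map is extended to one more vertex, all but at most $\Delta k\theta N$ unused vertices on the correct side keep it good. Every completely mapped edge has colour $c$.

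The next lemma allows us to use up one side entirely, including vertices that behave atypically. Call the partition $P\cup Q$ \emph{locally partite} if the link of every vertex is $(k-1)$-partite, with each part inside $P$ or inside $Q$.

\begin{lemma}[Absorbing Lemma]\label{lem:absorb}
In the setting above, let $j\ge1$, let $P\cup Q$ be locally partite, and put $X^+=\{v\in V:p_{j-1}(v,c)\ge1/5\}$. If
\[\frac N{5k}\le|P|\le\min\{|X^+|,\ |X|+\theta N\}\qquad\text{and}\qquad|Q|\le|Y|-\frac N{5k},\]
then there is a copy of $G$ in colour $c$.
\end{lemma}
\begin{proof}
Let $\kappa=5^{-\Delta^{k-1}}$ and choose $\theta\ll\beta\ll\kappa,1/k$. Every $v\in X$ for which $\{v\}$ is good lies in $X^+$, so $|X\setminus X^+|\le k\theta N$. We can therefore choose $X'$ with $X\cap X^+\subseteq X'\subseteq X^+$, $|X'|\ge|P|$ and $|X'\setminus X|\le(k+1)\theta N$.

Greedily choose a set $U\subseteq P$ of $\beta N$ vertices at pairwise distance at least $4$. For each $u\in U$, map the vertices of $N(u)$ independently and uniformly, those in $P$ to $X$ and those in $Q$ to $Y$, and call this map $\psi_u$. Say that $u$ \emph{accepts} $v\in X^+$ if $\psi_u(e-u)+v$ is a $k$-set of colour $c$ for every edge $e\ni u$. The link of $u$ is $(k-1)$-partite with parts of size at most $\Delta$, so Lemma~\ref{lem:box} shows that this has probability at least $\kappa$. By McDiarmid's inequality, with probability $1-o(1)$ every $v\in X^+$ is accepted by at least $\kappa\beta N/2$ members of $U$.

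Call $u$ \emph{spoilt} if $\psi_u$ is not injective, or its image meets $X\triangle X'$ or the image of another $\psi_{u'}$, or $\psi_u(e\cap N(u))$ is not good for some edge $e$ of $G$. This has probability $O(\beta)$. By Markov's inequality, we may fix an outcome in which, in addition, at most $\kappa\beta N/4$ vertices are spoilt. Let $U'$ be the set of the others, so $|U'|\ge\beta N/2$. Every edge of $G$ meets at most one set $N(u)$ with $u\in U$. Hence the union of the $\psi_u$ with $u\in U'$ is a good map.

Extend it greedily to a good map on $V(G)\setminus U'$, sending $P\setminus U'$ into $X\cap X'$ and $Q$ into $Y\setminus X'$. This is possible because each of these two sets always has at least $\beta N/2-(k+1)\theta N>\Delta k\theta N$ unused vertices.

Let $F$ be a set of $|U'|$ unused vertices of $X'$. Each $v\in F$ is accepted by at least $\kappa\beta N/4$ members of $U'$. By \eqref{eq:good}, each $u\in U'$ accepts all but at most $(\Delta k+k+1)\theta N<\kappa\beta N/4$ members of $F$. By Hall's theorem, the acceptance graph between $U'$ and $F$ has a perfect matching. No edge of $G$ contains two vertices of $U'$, so this matching completes the embedding.
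\end{proof}

In an extremal colouring, with the notation of Definition~\ref{def:extremal}, we define
\begin{equation}\label{eq:plus}
X^+=\{v:p_{j_2-1}(v,c_{j_2})\ge1/5\}\qquad\text{and}\qquad Y^+=\{v:p_{j_1}(v,c_{j_1})\ge1/5\}.
\end{equation}
If $d=k$, then $j_2-1=j_1$ and $c_{j_1}\ne c_{j_2}$, so $X^+\cup Y^+=V$. For $d<k$ a vertex may lie in neither set. We show that such a vertex lets the cycle run in an intermediate layer, where both sides have room.

\begin{lemma}\label{lem:twist}
Let $d=\gcd(n,k)<k$ and $N=n+n/d-1$. If the colouring is $(d,\theta^{k+1})$-extremal and some vertex $v$ lies outside $X^+\cup Y^+$, then there is a monochromatic $C_n^{(k)}$.
\end{lemma}
\begin{proof}
Choose $x_1,\dots,x_{k-1}\in X$ and $y_1,\dots,y_{k-1}\in Y$ independently and uniformly, and put $Z_t=\{v,x_1,\dots,x_t,y_{t+1},\dots,y_{k-1}\}$. With probability at least $1/2$, all these vertices are distinct, $Z_{j_1}$ does not have colour $c_{j_1}$, and $Z_{j_2-1}$ has colour $c_{j_2-1}$. In that event, let $t\ge j_1$ be least such that $Z_t$ has colour $c_t$. Then $j_1<t<j_2$, and $Z_{t-1}$ also has colour $c_t$. So for some fixed $j$ with $j_1<j<j_2$,
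\begin{equation}\label{eq:both}
\Pr(Z_{j-1}\text{ and }Z_j\text{ are both $k$-sets of colour }c_j)\ge1/(2k).
\end{equation}
This event depends only on the $k$ vertices $x_1,\dots,x_j,y_j,\dots,y_{k-1}$.

The subgroup of $\Z_k$ generated by $n$ has order $k/d$. Let $h=j-j_1$, so $0<h<k/d$. Let $I\subseteq\Z_k$ consist of $a$ non-trivial cosets of this subgroup together with $0,-n,\dots,-(h-1)n$. Then $|I|=j$, and
\[I\setminus(I-n)=\{0\},\qquad(I-n)\setminus I=\{-hn\}.\]
Let $G$ be the tight path on $1,\dots,n-1$ obtained by deleting the vertex $0$ from $C_n^{(k)}$. Let $P$ be the set of its vertices whose residue modulo $k$ lies in $I$, and let $Q$ be the rest. Every edge of $G$ has $j$ vertices in $P$.

The neighbours of $0$ form the pairs $\{t,\ n-k+t\}$ for $t\in[k-1]$, and each edge through $0$ contains one vertex from each pair. Here $t\in P$ exactly when $t\in I$, and $n-k+t\in P$ exactly when $t\in I-n$. So $j-1$ of the pairs lie in $P$, another $k-1-j$ lie in $Q$, and the pair with $t\equiv-hn$ has one vertex in each.

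Map $0$ to $v$, and map its neighbours independently and uniformly, those in $P$ to $X$ and those in $Q$ to $Y$. The last pair plays the role of $x_j,y_j$. By \eqref{eq:both} and Lemma~\ref{lem:box} with $b=2$, with probability at least $(2k)^{-2^k}$ every edge through $0$ is mapped to an edge of colour $c_j$. With probability $1-O(\theta)$, the map on the neighbours avoids $v$ and is a good map of $G$ with respect to $L_j$ and $c_j$. Fix an outcome with both properties.

We have $|X|\ge j_2n/k-\theta N$ and $|Y|\ge(k-j_1)n/k-\theta N$, whereas $|P|\le jn/k+k$ and $|Q|\le(k-j)n/k+k$. Each side thus has at least $n/(2k)$ spare vertices. So the good map extends greedily to all of $G$ while avoiding $v$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

All three lower bounds follow from Proposition~\ref{prop:lower}, so we only prove the upper bounds.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
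Assume $\eps\le1$, and let $1/n\ll1/r\ll1/s\ll\eps'\ll\eps,1/\Delta,1/k$. Put $\tau_i=t_i/n$. Each class meets all $n-k+1$ edges of $T$, so $\tau_{\min}\ge1/(2\Delta)$. Let
\[g=\frac{R_B(T)-n}{n}=\max_i\Big(\tau_i-\sum_{j<i}\tau_j\Big)\le1.\]
The gap of $\tau$ is at most $g$. Indeed, the subset sums of $\tau_1,\dots,\tau_i$ consist of those of $\tau_1,\dots,\tau_{i-1}$ together with their translates by $\tau_i$. The smallest translate exceeds the largest old sum by at most $g$, so the claim follows by induction on $i$.

Take a colouring on $N=\lfloor R_B(T)+\eps n\rfloor\le3n$ vertices. By Proposition~\ref{prop:treecomp} and Lemma~\ref{lem:sample}, with $\sigma$ the identity, there is an $(r,\sigma)$-robust $\tau$-packing of size at least
\[\Big(\frac{1-k/s}{1+g}-\eps'\Big)N\ge n+\eps'N.\]
Lemma~\ref{lem:embed}(i) gives a monochromatic copy of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
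Let $1/n\ll1/r\ll\eps\ll\theta\ll1/k$, put $d=\gcd(n,k)$, and take a colouring on $N=n+n/d-1$ vertices. If it is not $(d,\theta^{k+1})$-extremal, Lemma~\ref{lem:dichotomy} gives an $(r,\sigma_n)$-robust packing of size at least $n+\eps N/2$, and Lemma~\ref{lem:embed}(ii) finishes the proof.

So suppose it is extremal, and define $X^+$ and $Y^+$ by \eqref{eq:plus}. By Lemma~\ref{lem:twist} and the remark before it, we may assume $X^+\cup Y^+=V$. Since $N=(a+1)n/d+(d-a)n/d-1$, we have
\[|X^+|\ge(a+1)n/d\qquad\text{or}\qquad|Y^+|\ge(d-a)n/d.\]
Exchanging $X$ and $Y$ replaces $a$ by $d-1-a$ and swaps these two cases, so assume the first.

Let $P\subseteq\Z_n$ be the union of $a+1$ residue classes modulo $d$, and let $Q$ be its complement. Every edge of the cycle has $j_2$ vertices in $P$. The partition is locally partite, as the link of $u$ has parts $\{u+t,u+t-k\}$ for $t\in[k-1]$. Moreover, $N/(5k)\le|P|=(a+1)n/d\le|X|+\theta N$ and $|Q|=(d-a-1)n/d\le|Y|-N/(5k)$. Lemma~\ref{lem:absorb} gives a copy of $C_n^{(k)}$ in colour $c_{j_2}$.
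\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:balanced}]
Assume $\Delta\ge k$, and let $1/n\ll\eta,1/r\ll\eps\ll\theta\ll1/\Delta,1/k$. Take a colouring on $N=n+t_1-1$ vertices. Every $t_i$ is within $\eta n$ of $n/k$. If the colouring is not $(k,\theta^{k+1})$-extremal, then Lemma~\ref{lem:dichotomy}, with $\sigma$ the identity, gives a robust packing for uniform $\tau$ of size at least $(\frac k{k+1}+\eps)N\ge kt_k+\eps N/2$. Then Lemma~\ref{lem:embed}(i) applies with $kt_k$ in place of $n$.

Otherwise $X^+\cup Y^+=V$. Let $j=j_2=a+1$. Since the $t_i$ are non-decreasing,
\[(t_1+\dots+t_j)+(t_1+\dots+t_{k+1-j})\le n+t_1=N+1.\]
So $|X^+|\ge t_1+\dots+t_j$ or $|Y^+|\ge t_1+\dots+t_{k+1-j}$, and by symmetry we may assume the former. Let $P$ be the union of the $j$ smallest classes of $T$, and let $Q$ be the rest. This partition is locally partite. We have $|X|\ge jn/k-\theta N/2$ and $|Y|\ge(k+1-j)n/k-\theta N/2$, while $t_1\le|P|\le jn/k$ and $|Q|\le(k-j)n/k+k\eta n$. So Lemma~\ref{lem:absorb} gives a monochromatic copy of $T$.

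Finally, $P_n^{(k)}$ is a tight tree of maximum degree at most $k$ with $t_1=\lfloor n/k\rfloor$ and $t_k\le t_1+1$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

Our exact results require $n$ to be large in terms of $k$, and we have made no attempt to estimate $n_0$. It would be interesting to know from which length onwards the formulae for tight paths and cycles hold.

For unbalanced trees, Theorem~\ref{thm:tree} is only asymptotic. When the maximum in $R_B(T)$ is attained at some $i\ge2$, a nearly extremal colouring may contain vertices that fit on neither side. For cycles, Lemma~\ref{lem:twist} shows that one such vertex is always enough to finish the embedding. For a tree, the use that can be made of such a vertex seems to depend on how the classes are distributed among its subtrees.

\begin{question}
Is $R(T)=R_B(T)-1$ for every sufficiently large $k$-uniform tight tree $T$ of bounded maximum degree?
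\end{question}

For $k=2$ the answer is yes, even for maximum degree up to $cn$ \cite{MPY}. The degree bound is essential to our proof, since travelling is cheap only when few vertices lie close to a seed. We do not know how fast $\Delta(T)$ may grow before Theorem~\ref{thm:tree} fails for $k\ge3$.

\begin{thebibliography}{99}\small
\bibitem{AFL} N. Alon, P. Frankl and L. Lov\'asz. The chromatic number of Kneser hypergraphs. \emph{Trans. Amer. Math. Soc.} 298 (1986).
\bibitem{BMPP} J. B\"ottcher, R. Montgomery, O. Parczyk and Y. Person. Embedding spanning bounded degree graphs in randomly perturbed graphs. \emph{Mathematika} 66 (2020).
\bibitem{Burr} S. A. Burr. Generalized Ramsey theory for graphs---a survey. In \emph{Graphs and Combinatorics}, Springer, 1974.
\bibitem{BES} S. A. Burr, P. Erd\H{o}s and J. H. Spencer. Ramsey theorems for multiple copies of graphs. \emph{Trans. Amer. Math. Soc.} 209 (1975).
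\bibitem{CL} Y. Chen and A. Lo. Embedding loose trees in $k$-uniform hypergraphs. arXiv:2502.04783.
\bibitem{Chung} F. R. K. Chung. Regularity lemmas for hypergraphs and quasi-randomness. \emph{Random Structures Algorithms} 2 (1991).
\bibitem{EMRSS} O. Ebsen, G. S. Maesaka, C. Reiher, M. Schacht and B. Sch\"ulke. Embedding spanning subgraphs in uniformly dense and inseparable graphs. \emph{Random Structures Algorithms} 57 (2020).
\bibitem{Erd} P. Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.} 2 (1964).
\bibitem{FS} R. J. Faudree and R. H. Schelp. All Ramsey numbers for cycles in graphs. \emph{Discrete Math.} 8 (1974).
\bibitem{FR} P. Frankl and V. R\"odl. The uniformity lemma for hypergraphs. \emph{Graphs Combin.} 8 (1992).
\bibitem{GG} L. Gerencs\'er and A. Gy\'arf\'as. On Ramsey-type problems. \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 10 (1967).
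\bibitem{GGR} O. Goldreich, S. Goldwasser and D. Ron. Property testing and its connection to learning and approximation. \emph{J. ACM} 45 (1998).
\bibitem{HLPRRS} P. Haxell, T. \L uczak, Y. Peng, V. R\"odl, A. Ruci\'nski and J. Skokan. The Ramsey number for 3-uniform tight hypergraph cycles. \emph{Combin. Probab. Comput.} 18 (2009), 165--203.
\bibitem{HLT} P. Haxell, T. \L uczak and P. Tingley. Ramsey numbers for trees of small maximum degree. \emph{Combinatorica} 22 (2002).
\bibitem{Lang} R. Lang. Tiling dense hypergraphs. arXiv:2308.12281.
\bibitem{LS} R. Lang and N. Sanhueza-Matamala. A hypergraph bandwidth theorem. arXiv:2412.14891.
\bibitem{LPk} A. Lo and V. Pfenninger. Almost partitioning every 2-edge-coloured complete $k$-graph into $k$ monochromatic tight cycles. \emph{Innov. Graph Theory} 1 (2024).
\bibitem{LP4} A. Lo and V. Pfenninger. The Ramsey number for 4-uniform tight cycles. arXiv:2111.05276.
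\bibitem{Luc} T. \L uczak. $R(C_n,C_n,C_n)\le(4+o(1))n$. \emph{J. Combin. Theory Ser. B} 75 (1999).
\bibitem{McD} C. McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, Cambridge University Press, 1989.
\bibitem{MPY} R. Montgomery, M. Pavez-Sign\'e and J. Yan. Ramsey numbers of trees. arXiv:2509.07934.
\bibitem{NSZ} S. Norin, Y. R. Sun and Y. Zhao. Asymptotics of Ramsey numbers of double stars. Preprint, 2016.
\bibitem{OS} G. R. Omidi and M. Shahsiah. Ramsey numbers of 3-uniform loose paths and loose cycles. \emph{J. Combin. Theory Ser. A} 121 (2014).
\bibitem{PP} Y. Pehova and K. Petrova. Embedding loose spanning trees in 3-uniform hypergraphs. arXiv:2301.09630.
\bibitem{Pf} V. Pfenninger. On $k$-uniform tight cycles: the Ramsey number for $C_{kn}^{(k)}$ and an approximate Lehel's conjecture. arXiv:2406.14468.
\bibitem{Rosta} V. Rosta. On a Ramsey-type problem of J. A. Bondy and P. Erd\H{o}s, I and II. \emph{J. Combin. Theory Ser. B} 15 (1973).
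\bibitem{San} M. Sankar. The Tur\'an density of 4-uniform tight cycles. Preprint, 2024.
\end{thebibliography}

\end{document}
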